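\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\taucov}{\tau_{\mathrm{cov}}}
\newcommand{\GC}{\mathcal{C}_1}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hk}{\mathsf{p}}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{\bf The limit law of the cover time of the giant component}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limiting distribution of the cover time of the giant component of the Erd\H{o}s--R\'enyi graph $G(n,(1+\eps)/n)$, both for fixed $\eps>0$ and for $\eps\to0$ with $\eps^3n\to\infty$. In either regime only the leading order was known. We show that the walk covers the giant after
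$\varphi\, n\,(\log N+\frac12\log\log N+K+\xi_n)^2$
steps, where $\varphi$ is the Cooper--Frieze constant, $N$ is explicit and of order $\eps^3n$, and $\xi_n$ converges to a standard Gumbel variable. This holds for a typical graph and from every starting vertex. The expected cover time is given by the same formula, with $\xi_n$ tending to Euler's constant. We also identify $K$. Near criticality it is determined by the singular solution of $yf''=f+f^2/2$ and by the effective resistance of the Yule tree. These results follow from a general limit theorem for graphs decorated with subcritical Galton--Watson trees.
\end{abstract}

\section{Introduction}

Run simple random walk on a finite connected graph $G$, let $\taucov$ be the number of steps after which no vertex remains unvisited, and put $\tcov=\max_v\bE_v\taucov$. The size of $\tcov$ is now well understood. After the entropy bounds of \cite{KKLV,BDNP}, Ding, Lee and Peres \cite{DLeeP} determined it up to a constant factor in terms of the Gaussian free field. Ding \cite{Ding} and Zhai \cite{Zhai} obtained the leading constant when hitting times are of smaller order.

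Limit laws for $\taucov$ lie beyond the precision of this theory. They have been proved for tori of dimension at least three \cite{Belius}, for many transitive graphs \cite{BHT}, for the binary tree \cite{CLS,DRZ}, and recently in two dimensions \cite{LS,Zhou,DRZ2}. See also \cite{HK} for the second order on random regular graphs. For the giant component of a random graph, whose geometry is far from homogeneous, two questions have remained:
\begin{description}
\item[(i)] What are the terms of the cover time beyond the first?
\item[(ii)] On what scale does the cover time fluctuate, and according to what law?
\end{description}
We answer both, from the edge of the critical window to any constant average degree.

The answers come from a general theorem. Let $H$ be a connected graph on $k$ vertices, with loops and multiple edges allowed, which we call the \emph{core}. Write $d_x$ for its degrees, $\lambda$ for the smallest nonzero eigenvalue of its combinatorial Laplacian, and $g$ for the pseudoinverse of the Laplacian. Let $\mu=e^{-a}<1$, and form $G=(V,E)$ by attaching to each vertex of $H$ an independent Galton--Watson tree with Poisson$(\mu)$ offspring (a PGW$(\mu)$ tree).

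The trees enter the result through one constant. Put
\begin{equation}\label{psi}
\Psi(y)=\int_0^\infty e^{-t-y/t}\,dt,\qquad\text{so that}\qquad \Psi(y)\sim\sqrt\pi\,y^{1/4}e^{-2\sqrt y}\quad(y\to\infty).
\end{equation}
Let $e^{-F(\ell)}$ be the probability that a walk on a PGW$(\mu)$ tree, crossing each edge at rate $1$, covers the tree before spending time $\ell$ at the root. Let $f$ be the positive solution of
\begin{equation}\label{ode}
yf''=f+\tfrac12f^2\quad\text{on }(0,\infty),\qquad f(0+)=\infty,\quad f(\infty)=0 .
\end{equation}
Define
\[
B(a)=\lim_{\ell\to\infty}\frac{F(\ell)}{a\Psi(a\ell)}\quad(a>0),\qquad B(0)=\lim_{y\to\infty}\frac{f(y)}{\Psi(y)} .
\]
Section \ref{sec-tree} shows that $f$ exists and is unique, and that these limits exist in $(0,\infty)$. Below, $\bP_v$ is the law of the walk from $v$ on the given graph, and $\gamma$ is Euler's constant.

\begin{theorem}\label{general}
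Consider a sequence of cores $H$ and parameters $a$, where $a$ is either constant or tends to $0$, and write $a_\infty=\lim a$. Suppose that $N=ak\to\infty$ and that, for some constants $C$ and $\theta>1$:
\begin{enumerate}
\item[(A)] $\sum_xd_x^2\le Ck$ and $\lambda\ge a^2N^{-1/2}$;
\item[(B)] the vertices of $H$ are covered by a family $\mathcal P$ of paths, each with at most $\lceil1/a\rceil$ vertices, such that $\sum_{P\in\mathcal P}\max_{x\in P}e^{\theta ag(x,x)}\le CN$.
\end{enumerate}
Put $W=k^{-1}\sum_xe^{ag(x,x)}$ and $z_0=\log N+\frac12\log\log N+\log\big(\sqrt{\pi/2}\,B(a_\infty)W\big)$. Then, in probability over the trees,
\[
\max_{v\in V}\,\sup_{s\in\mathbb R}\Big|\bP_v\Big(\sqrt{2a\taucov/|E|}\le z_0+s\Big)-e^{-e^{-s}}\Big|\to0
\qquad\text{and}\qquad \sqrt{2a\tcov/|E|}-z_0\to\gamma .
\]
\end{theorem}

Now let $\GC$ be the largest component of $G(n,c/n)$, where $c=1+\eps>1$. Let $\mu<1$ solve $\mu e^{-\mu}=ce^{-c}$, and set
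\[
a=\log(1/\mu),\qquad \rho=1-\mu/c,\qquad \varphi(c)=\frac{c\rho(2-\rho)}{4a},\qquad N=a\rho(1-\mu)n .
\]
As $\eps\to0$ we have $\varphi(c)\to1$ and $N\sim2\eps^3n$. For fixed $c$, Cooper and Frieze \cite{CF} proved that $\tcov(\GC)\sim\varphi(c)n\log^2n$. Barlow, Ding, Nachmias and Peres \cite{BDNP} followed the order of $\tcov(\GC)$ through the phase transition. They showed that it is $n$ in the critical window and $n\log^2(\eps^3n)$ just above it. Frieze, Pegden and Tkocz \cite{FPT} then proved that the constant in the latter regime is $1$. The Gaussian estimate of \cite{Zhai} has an error of order $n\log^{3/2}N$ here, which hides everything after the leading term.

One more ingredient is needed to state the result. Let $\cR$ be the effective resistance from the root to infinity in a Galton--Watson tree with offspring $D$ and i.i.d.\ edge resistances $\omega$. For fixed $c$, the variable $D$ is Poisson$(c-\mu)$ conditioned to be at least $2$, and $\P(\omega=aj)=(1-\mu)\mu^{j-1}$ for $j\ge1$. For $c\to1$, we take $D=2$ and $\omega$ standard exponential, which gives the Yule tree.

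\begin{theorem}\label{giant}
Suppose that $c>1$ is fixed, or that $\eps\to0$ and $\eps^3n\to\infty$. Then $\E e^{\cR}<\infty$. Put
\[
K=\log\big(\sqrt{\pi/2}\,B(a_\infty)\,\E e^{\cR}\big),\qquad z_n=\log N+\tfrac12\log\log N+K .
\]
The following hold in probability over the graph.
\begin{enumerate}
\item[(a)] $\displaystyle\max_{v\in\GC}\,\sup_{s\in\mathbb R}\big|\bP_v\big(\taucov\le\varphi(c)\,n\,(z_n^2+2sz_n)\big)-e^{-e^{-s}}\big|\to0$.
\item[(b)] $\tcov(\GC)=\varphi(c)\,n\,\big(z_n+\gamma+o(1)\big)^2$.
\end{enumerate}
\end{theorem}

Thus the second term of the cover time is $\varphi(c)n\log N\log\log N$. The walk fluctuates on the scale $n\log N$, and the randomness of the graph is invisible on that scale.

\medskip\noindent{\bf Remark.} Since $\eps^3n$ may grow arbitrarily slowly, the theorem also describes the exit from the critical window. If $\eps=\ell n^{-1/3}$, and we let $n\to\infty$ and then $\ell\to\infty$, then $\sqrt{\taucov/n}-3\log\ell-\frac12\log\log\ell$ converges in law to a Gumbel variable plus a constant.

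\medskip
The proof conditions on the time spent at each vertex of the core, after which the trees are covered independently. Counting unvisited vertices gives the wrong answer, since they come in clusters, whose size diverges as $\eps\to0$. We count unfinished trees instead, through a nonlinear recursion for $F$. The tail of $F$ turns out to be a mixture of exponentials, so that only one- and two-point Laplace transforms are needed on the core.

The role of deep pendant trees was recognized in \cite{CF}, and the use of the structure theorem of \cite{DKLP} follows \cite{BDNP}. Recursions for covering a tree through its occupation times go back to Aldous \cite{Aldous}; see also \cite{ACMM}. Lemma \ref{laplace} is a version of an inequality of Aldous and Brown \cite{AB}.

\section{Cover time of subcritical Galton--Watson trees}\label{sec-tree}

From now on walks run in continuous time and cross each edge at rate $1$, so that the jump chain is simple random walk. The parameter $a$ is bounded above. The constants $C,c'>0$ may change from line to line, and do not depend on $a$ within its range.

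Let $(Y_t)$ be the diffusion on $[0,\infty)$ with generator $\ell\,\partial_\ell^2$, started at $\ell$ and absorbed at $0$ at time $\zeta$. Then $Y_t$ is a sum of Poisson$(\ell/t)$ many exponential variables of mean $t$. Hence $\P_\ell(\zeta\le t)=e^{-\ell/t}$ and $\E_\ell e^{-\beta\zeta}=\Psi(\beta\ell)$ for $\beta>0$. It follows that $y\Psi''=\Psi$ and that
\begin{equation}\label{mart}
e^{-\beta(t\wedge\zeta)}\Psi(\beta Y_t)\quad\text{is a martingale.}
\end{equation}
Chernoff's bound gives
\begin{equation}\label{chernoff}
\P_\ell(Y_t\le\ell')\le\exp\big(-(\sqrt\ell-\sqrt{\ell'})^2/t\big)\qquad(\ell'\le\ell).
\end{equation}

Run the walk on a finite rooted tree $T$ until it has spent time $\ell$ at the root. Let $q_T(\ell)$ be the probability that some vertex is unvisited, with $q_T(0)=1$. Given the time $\ell'$ spent at a vertex, the walk enters each of its children a Poisson$(\ell')$ number of times, independently. Each entry contributes a standard exponential amount of time at that child. So the occupation times along a path from the root are distributed as $Y_0,Y_1,Y_2,\dots$.

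Let $T$ be a PGW$(\mu)$ tree, and write $\bar F=1-e^{-F}=\E q_T$, with $F(0)=\infty$. Poisson thinning of the children of the root gives
\begin{equation}\label{rec}
F=Q\bar F\quad\text{on }(0,\infty),\qquad\text{where}\quad Qw(\ell)=\mu\,\E_\ell w(Y_1).
\end{equation}
The function $F$ is nonincreasing. It is the increasing limit of the functions $F_h$ obtained by cutting $T$ at depth $h$. These satisfy $F_h(0)=\infty$, and $F_0=0$ and $F_{h+1}=Q(1-e^{-F_h})$ on $(0,\infty)$.

\begin{proposition}\label{tree}
\begin{enumerate}
\item[(a)] $\bar F(\ell)\ge c'a\Psi(a\ell)$ for all $\ell\ge0$, and $F(\ell)\le Ca\Psi(a\ell)$ for $a\ell\ge1$.
\item[(b)] If $a$ is constant or tends to $0$, and $a\ell\to\infty$, then $F(\ell)\sim B(a_\infty)\,a\Psi(a\ell)$.
\item[(c)] $\E\,q_T(\ell)^2\le Ca\,e^{-\frac52\sqrt{a\ell}}$ for $a\ell\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (a)]
Let $Z_h$ be the size of generation $h$, and let $\alpha_h=\P(Z_h>0)$. We have $\E Z_h^2=\mu^h(1+\mu+\dots+\mu^h)$. We also have $\alpha_{h+1}\le1-e^{-\alpha_h}\le2\alpha_h/(2+\alpha_h)$. Therefore
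\begin{equation}\label{surv}
\mu^h\max\big\{1-\mu,\tfrac1{h+1}\big\}\le\alpha_h\le\tfrac2h .
\end{equation}
Looking only at one deepest vertex gives $\bar F(\ell)\ge\E_\ell\alpha_{\lceil\zeta\rceil}$. Hence
\begin{equation}\label{lower}
\bar F(\ell)\ge\mu(1-\mu)\Psi(a\ell)\quad(\ell\ge0),\qquad\quad \bar F(\ell)\ge c'/\ell\quad(1\le\ell\le1/a).
\end{equation}

For the upper bound, let $v(y)=C_0\big(\Psi(y)+(1-y)_+^3/y\big)$. This function is $C^2$ on $(0,\infty)$ and satisfies $yv''\le v+2C_0y^{-2}\one_{\{y<1\}}$. Since $yv(y)/C_0$ is bounded below on $(0,1)$, a large absolute constant $C_0$ gives $yv''\le v+v^2/2$. So $\bar v(\ell)=av(a\ell)$ satisfies $\ell\bar v''\le a\bar v+\bar v^2/2$, and $\bar v(0+)=\infty$.

Let $\phi_t(x)=x/(1+tx/2)$, with $\phi_t(\infty)=2/t$. This function is increasing and concave in $x$, and $\partial_t\phi_t=-\frac12x^2\phi_t'$. Before time $\zeta$, the drift of $e^{-at}\phi_t(\bar v(Y_t))$ is therefore at most
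\[
ae^{-at}\big(\bar v\,\phi_t'(\bar v)-\phi_t(\bar v)\big)\le0 .
\]
The process is continuous at $\zeta$ and decreasing afterwards, so it is a nonnegative supermartingale. As $1-e^{-x}\le\phi_1(x)$, we obtain $Q(1-e^{-\bar v})\le\bar v$. By induction $F_h\le\bar v$ for every $h$. Thus, for every $a>0$,
\begin{equation}\label{upper}
F(\ell)\le av(a\ell),
\end{equation}
which completes the proof of (a).
\end{proof}

For part (b), put $\Delta=F-\bar F$ on $(0,\infty)$ and $\Delta(0)=0$, so that $0\le\Delta\le F^2/2$. Also put $\Psi_*(\ell)=\Psi(9a\ell/4)$. By \eqref{psi}, $\Psi(a\ell)^2/\Psi_*(\ell)\to0$ as $a\ell\to\infty$.

\begin{proof}[Proof of (b) for constant $a$]
Iterating \eqref{rec}, and using $F\le1$ on $(0,\infty)$, gives
\[
F(\ell)=\E_\ell\mu^{\lceil\zeta\rceil}-\sum_{h\ge1}\mu^h\,\E_\ell\Delta(Y_h)=\sum_{h\ge1}\mu^he^{-\ell/h}\big(1-\mu-I(\ell/h^2,1/h)\big),
\]
where, by the explicit law of $Y_h$,
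\[
I(\xi,\xi')=\int_0^\infty\Delta(s)\,e^{-\xi's}\sum_{j\ge1}\frac{\xi^js^{j-1}}{j!\,(j-1)!}\,ds .
\]
The series is at most $\xi e^{2\sqrt{\xi s}}$, and $\Delta(s)\le C\Psi(as)^2$. So $I$ is bounded and continuous on $[0,9a/4]\times[0,1]$.

By Laplace's method $\sum_h\mu^he^{-\ell/h}\sim\Psi(a\ell)/a$, and this sum concentrates on $h\sim\sqrt{\ell/a}$. The terms with $\ell/h^2>9a/4$, that is, with $h<h_1=\frac23\sqrt{\ell/a}$, are negligible. Indeed $\Delta\le C\Psi_*$, so \eqref{mart} gives
\[
\sum_{h<h_1}\mu^h\,\E_\ell\Delta(Y_h)\le C\sum_{h<h_1}e^{5ah/4}\Psi_*(\ell)\le Ce^{\frac56\sqrt{a\ell}}\,\Psi_*(\ell)=o(\Psi(a\ell)).
\]
Hence (b) holds with $B(a)=(1-\mu-I(a,0))/a^2$, which is positive by (a).
\end{proof}

\begin{proof}[Proof of (b) for $a\to0$]
Let $f_a(y)=F(y/a)/a$ and $\bar f_a(y)=\bar F(y/a)/a$. We first show that $f_a\to f$. The $f_a$ are monotone and bounded by $v$, so every sequence has a subsequence converging pointwise to some $f$. By \eqref{lower} and \eqref{upper}, $f$ is positive, $f(0+)=\infty$ and $f(\infty)=0$.

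Let $(P_t)$ be the semigroup of $Y$ killed at $0$. Its explicit density shows that it is symmetric with respect to $dy/y$. By scaling, \eqref{rec} reads
\[
f_a(y)=e^{-a}\big(P_a\bar f_a(y)+a^{-1}e^{-y/a}\big).
\]
Integrate this against $\chi(y)\,dy/y$ for $\chi\in C_c^\infty(0,\infty)$, and move $P_a$ onto $\chi$. On a compact neighborhood of the support of $\chi$ we have
\[
P_a\chi=\chi+ay\chi''+O(a^2),\qquad \bar f_a=f_a-\tfrac12af_a^2+O(a^2).
\]
Outside this neighborhood, $\bar f_a\le1/a$, and $\int|P_a\chi|\,dy/y=O(a^3)$ by symmetry and a sixth moment bound. The terms of order $a$ give $\int f\chi''\,dy=\int(f+f^2/2)\chi\,dy/y$. So $f$ is smooth and solves \eqref{ode}.

For uniqueness, note that any positive solution of \eqref{ode} is convex, hence decreasing. In the variable $x=2\sqrt y$ the equation is $f''-f'/x=f+f^2/2$. Let $f_1,f_2$ be two solutions and let $\eta>0$. The function $f_1(x)-f_2(x-\eta)$ tends to $-\infty$ at $\eta$ and to $0$ at infinity. At a positive maximum we would have
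\[
f_1+\tfrac12f_1^2=f_1''-f_1'/x\le f_2''-f_2'/(x-\eta)=f_2+\tfrac12f_2^2 ,
\]
with $f_2$ evaluated at $x-\eta$, which is impossible. Letting $\eta\to0$ gives $f_1\le f_2$. Thus the solution is unique, and $f_a\to f$ locally uniformly.

It remains to control the tails uniformly in $a$. Let $\Phi(\ell)=a\E_\ell\mu^{\lceil\zeta\rceil}$. Then $Q\Phi=\Phi$ on $(0,\infty)$ and $\mu a\Psi(a\ell)\le\Phi(\ell)\le a\Psi(a\ell)$. Fix $y_0\ge2$, and put $B_0=f(y_0)/\Psi(y_0)$ and $w=\bar F-B_0\Phi$. Let $\sigma$ be the first integer $h$ with $aY_h\le y_0$. Since $w=Qw-\Delta$ on $(0,\infty)$,
\[
w(\ell)=\E_\ell\,\mu^\sigma w(Y_\sigma)-\E_\ell\sum_{h<\sigma}\mu^h\Delta(Y_h).
\]
Given $\eta>0$, choose $\eta'\in(0,1)$ so that, for small $a$, we have $|w|\le\eta\Phi$ whenever $a\ell\in[y_0-\eta',y_0]$. For small $a$ we also have $|w|\le2$ everywhere. By \eqref{chernoff}, for small $a$ and all $a\ell>y_0$,
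\[
\P_\ell(aY_1<y_0-\eta')\le a^2\Psi(a\ell)^2 .
\]
Together with $\Delta(\ell)\le Ca^2\Psi(a\ell)^2$, this gives
\begin{equation}\label{werr}
|w(\ell)|\le\eta\Phi(\ell)+C\vartheta(y_0)\,a^2\,\E_\ell\sum_{h<\sigma}\mu^h\Psi_*(Y_h),
\end{equation}
where $\vartheta(y_0)=\sup_{y\ge y_0}\Psi(y)^2/\Psi(9y/4)$ tends to $0$ as $y_0\to\infty$.

By \eqref{mart}, $Q\Psi_*(\ell)\ge e^{5a/4}(\Psi_*(\ell)-e^{-\ell})\ge(1+a)\Psi_*(\ell)$ for $a\ell\ge1$ and small $a$. Optional stopping therefore yields
\[
a\,\E_\ell\sum_{h<\sigma}\mu^h\Psi_*(Y_h)\le\E_\ell\,\mu^\sigma\Psi_*(Y_\sigma)\le\E_\ell\,\mu^\sigma\Psi(aY_\sigma)\le\Psi(a\ell).
\]
Substituting in \eqref{werr}, we conclude that
\[
\limsup_{a\to0}\ \sup_{y\ge y_0}\big|f_a(y)/\Psi(y)-B_0\big|\le C\vartheta(y_0).
\]
Letting $y_0\to\infty$ shows both that $B(0)$ exists and that (b) holds. Positivity follows from (a).
\end{proof}

\begin{proof}[Proof of (c)]
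Let $b=\lceil1/a\rceil$ and $y=a\ell$. For $j\ge1$, let $\mathcal N_j$ be the set of vertices at depth $jb$ that have a descendant $b$ levels below them. Every vertex lies at most $2b$ levels below the root or below a vertex of some $\mathcal N_j$. Distinguish whether that ancestor has occupation time at most $\ell/100$, and use \eqref{chernoff}. This gives $q_T(\ell)\le q_1+q_2$, where
\[
q_1=\sum_{j\ge1}|\mathcal N_j|\,e^{-0.81\ell/(jb)},\qquad q_2=\sum_{x}q_{T(x)}(\ell/100).
\]
Here $x$ ranges over all vertices whose depth is a multiple of $b$, and $T(x)$ consists of $x$ and the $2b$ levels below it. As $q_T\le1$, we have $q_T^2\le2q_1^2+2q_2$.

By \eqref{surv}, $\E|\mathcal N_j|^2\le\alpha_b\E Z_{jb}+\alpha_b^2\E Z_{jb}^2\le Ca\mu^{jb}$. Use Minkowski's inequality and the bound $s/2+0.81y/s\ge s/100+1.26\sqrt y$ with $s=ajb\ge j$. The result is $\E q_1^2\le Cae^{-2.52\sqrt y}$.

Next, $\E q_2\le CF_{2b}(\ell/100)$. Let $F_h^*$ and $F^*$ correspond to the parameter $400a$. Since $1-e^{-tx}\le t(1-e^{-x})$ for $t\ge1$, induction on $h$ gives $F_h\le e^{399ah}F_h^*$. By \eqref{upper}, $\E q_2\le CF^*(\ell/100)\le Ca\Psi(4y)$, which proves (c).
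\end{proof}

\section{Proof of Theorem \ref{general}}

Write $r_{xx'}=ag(x,x')$, $r_x=r_{xx}$ and $\delta=a/(\lambda k)$. Let $\nu$ be the uniform measure on $H$. The hypotheses give
\begin{equation}\label{hyp}
\delta\le N^{-1/2},\qquad|\mathcal P|\le CN,\qquad\max_xr_x\le C\log N,\qquad k^{-1}\sum_xe^{\theta r_x}\le C .
\end{equation}
In particular $1\le W\le C$.

We measure time by a \emph{clock} equal to $a/k$ times the total time spent in $H$. Let $L_x(y)$ be $a$ times the time spent at $x\in H$ when the clock reaches $y$. Let $U$ be the value of the clock when $G$ is covered.

The \emph{trace} of the walk on $H$, parametrized by the clock, crosses each edge at rate $k/a$. It does not depend on the trees. Given the trace, the excursions into different trees are independent. For a walk started in $H$, the tree $T_x$ at $x$ is unfinished at clock $y$ with conditional probability $q_x(L_x(y))$, where $q_x(L)=q_{T_x}(L/a)$.

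The trace has stationary law $\nu$ and spectral gap $1/\delta$. Let $(\gamma_i,u_i)$ be its nontrivial eigenpairs, orthonormal in $L^2(\nu)$. Its transition density with respect to $\nu$ is $\hk_y(x,x')=1+\sum_ie^{-\gamma_iy}u_i(x)u_i(x')$, and $r_{xx'}=\sum_iu_i(x)u_i(x')/\gamma_i$. By Cauchy--Schwarz and \eqref{hyp},
\begin{gather}
|\hk_y(x,x')-1|\le C\delta\log N\quad(y\ge\tfrac12),\qquad\int_0^1\hk_y(x,x')\,dy\le1+\sqrt{r_xr_{x'}},\label{heat}\\
k^{-1}\sum_{x'}r_{xx'}^2\le\delta r_x .\label{offdiag}
\end{gather}

\subsection{Occupation times of the core}

\begin{lemma}\label{laplace}
Let $x_1,\dots,x_j\in H$ and $t_1,\dots,t_j>0$. Let $M$ be the matrix with entries $r_{x_ix_l}+t_i\one_{\{i=l\}}$, and put $\kappa=\one^{\mathsf T}M^{-1}\one$. Then
\[
(1-\kappa\delta)\,e^{-\kappa y}\le\bE_\nu\exp\Big(-\sum_iL_{x_i}(y)/t_i\Big)\le e^{-\kappa y/(1+\kappa\delta)} .
\]
\end{lemma}

\begin{proof}
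Let $\cE(u)$ be the sum of the squared increments of $u$ over all edges. By the Feynman--Kac formula, the expectation equals $\langle1,e^{-y\mathcal A}1\rangle_\nu$, where $\mathcal A$ has quadratic form
\[
\mathcal A(u)=\cE(u)/a+\sum_iu(x_i)^2/t_i .
\]
The minimum of $\mathcal A(u)$ subject to $\nu(u)=1$ is $\kappa$, attained at $u(x)=1-\sum_i(M^{-1}\one)_i\,r_{xx_i}$. So every $u$ satisfies $\nu(u)^2\le\mathcal A(u)/\kappa$, and also $\Var_\nu u\le\delta\mathcal A(u)$. Hence the lowest eigenvalue of $\mathcal A$ lies in $[\kappa/(1+\kappa\delta),\kappa]$, and its normalized eigenfunction has $\nu(u)^2\ge1-\kappa\delta$. Both bounds now follow from the spectral decomposition.
\end{proof}

\begin{lemma}\label{lln}
Let $\Sigma(y)=k^{-1}\sum_x\Psi(L_x(y))/\Psi(y)$.
\begin{enumerate}
\item[(a)] $\bE_\nu\Psi(L_x(y))\le e^{r_x+\delta}\,\Psi(y)$ for all $x$ and $y$.
\item[(b)] If $y\to\infty$, then $\Sigma(y)-W\to0$ in $\bP_\nu$-probability.
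\item[(c)] There is a constant $y_2$ such that $\bP_\nu(\Sigma(y)\le c')\le CN^{-1/4}$ for all $y\ge y_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{psi} and Lemma \ref{laplace}, $\bE_\nu\Psi(L_x(y))\le\int_0^\infty e^{-t-y/(t+r_x+\delta)}\,dt$, which gives (a).

Fix a constant $R$, let $H_R=\{x:r_x\le R\}$, and put
\[
\Xi_x=\int_{\sqrt y/2}^{2\sqrt y}e^{-t-L_x(y)/t}\,dt\le\Psi(L_x(y)).
\]
The lower bound of Lemma \ref{laplace} and Laplace's method give $\bE_\nu\Xi_x\ge(1-o(1))e^{r_x}\Psi(y)$ as $y\to\infty$, uniformly on $H_R$.

Now take $x,x'\in H_R$ and $t,t'\in[\sqrt y/2,2\sqrt y]$, and write $A=t+r_x$ and $A'=t'+r_{x'}$. The corresponding $\kappa$ satisfies
\[
\frac4{\sqrt y}\ge\kappa=\frac{A+A'-2r_{xx'}}{AA'-r_{xx'}^2}\ge\frac1A+\frac1{A'}-\frac{8|r_{xx'}|}y .
\]
Lemma \ref{laplace} then gives $\bE_\nu\Xi_x\Xi_{x'}\le e^{8|r_{xx'}|+C\delta}\,\bE_\nu\Xi_x\,\bE_\nu\Xi_{x'}$ for $y\ge1$ and large $N$. Since $|r_{xx'}|\le R$, it follows from \eqref{offdiag} that
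\[
\Var\Big(k^{-1}\sum_{x\in H_R}\Xi_x\Big)\le C_RN^{-1/4}\Psi(y)^2 .
\]
Choose $R$ so that $|H_R|\ge k/2$. Chebyshev's inequality then gives (c).

For (b), note that by (a) and \eqref{hyp} the vertices outside $H_R$ contribute at most $Ce^{-(\theta-1)R}$ to both $\bE_\nu\Sigma$ and $W$. On $H_R$ we have $\bE_\nu[\Psi(L_x)-\Xi_x]=o(\Psi(y))$. Let $y\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{lemma}\label{minimum}
Let $y_*=\frac14\log^2N$ and $y_1=\log^{3/2}N$, and let $\mathcal G=\{\min_xL_x(y_*)\ge y_1/4\}$. Then $\bP_\nu(\mathcal G^c)\le N^{-c'}$ for large $N$.
\end{lemma}

\begin{proof}
Choose one vertex $x$ in each path $P\in\mathcal P$. Apply Lemma \ref{laplace} with $t=\log^{3/4}N$, and use $y_*/s\ge\sqrt\theta\log N-\theta s$ for $s>0$. This gives
\[
\bP_\nu(L_x(y_*)\le y_1)\le e^{y_1/t-y_*/(t+r_x+\delta)}\le N^{-\sqrt\theta+o(1)}e^{\theta r_x}.
\]
By (B), the sum of these probabilities over $\mathcal P$ is at most $N^{1-\sqrt\theta+o(1)}$.

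Now run the walk on $H$ from its first visit to $x$ until it has spent time $\ell=y_1/a$ there, and let $(\ell_v)$ be the occupation times of this stretch. Let $\Gamma$ be an independent Gaussian free field on $H$ with $\Gamma_x=0$. The generalized second Ray--Knight theorem \cite{EKMRS} states that $(\ell_v+\frac12\Gamma_v^2)_v$ has the law of $(\frac12(\Gamma_v+\sqrt{2\ell})^2)_v$. Therefore
\[
\bP\Big(\min_{v\in P}\ell_v<\ell/4\Big)\le2\,\P\Big(\max_{v\in P}|\Gamma_v|>0.4\sqrt\ell\Big).
\]
The variance of $\Gamma_v-\Gamma_{v'}$ is an effective resistance, so it is at most the distance along $P$. The Sudakov--Fernique comparison with a Gaussian random walk gives $\E\max_P|\Gamma|\le Ca^{-1/2}$. By Gaussian concentration, the right side above is at most $Ce^{-c'y_1}$. A union bound over $\mathcal P$ finishes the proof.
\end{proof}

\subsection{The limit law}

Put $y(s)=(z_0+s)^2/4$ and $B=B(a_\infty)$. By \eqref{psi} and the choice of $z_0$,
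\begin{equation}\label{center}
NBW\,\Psi(y(s))\to e^{-s}\qquad\text{for each fixed }s .
\end{equation}
Fix $s$ and write $y=y(s)$, which exceeds $y_*$ for large $N$. Let $H'=\{x:r_x\le\log^{1/6}N\}$ and $y_3=\log^{2/3}N$. For a trace started from $\nu$, define
\[
S^+=\sum_{x\in H}q_x(L_x(y)),\qquad S^-=\sum_{x\in H'}q_x(L_x(y)+y_3),\qquad S_2=\sum_{x\in H}q_x(L_x(y))^2 .
\]
We claim that, in probability jointly over the trees and the trace,
\begin{equation}\label{sums}
S^+\to e^{-s},\qquad S^-\to e^{-s},\qquad S_2\to0 .
\end{equation}

To see this, condition on the trace and assume $\mathcal G$, so that all $L_x(y)$ are large. By Proposition \ref{tree}(b), the conditional mean of $S^+$ is $(1+o(1))NB\,\Psi(y)\Sigma(y)$. This tends to $e^{-s}$ by Lemma \ref{lln}(b) and \eqref{center}.

The conditional mean of $S^-$ has the same limit. Indeed, $y_3=o(\sqrt{y_1})$ gives $\Psi(L_x+y_3)\sim\Psi(L_x)$ uniformly in $x$. The vertices outside $H'$ are negligible by Lemma \ref{lln}(a) and \eqref{hyp}.

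By Proposition \ref{tree}(c), the conditional mean of $S_2$ is $o(1)\,N\Psi(y)\Sigma(y)$, which tends to $0$. Since the trees are independent, this mean also bounds the conditional variances of $S^\pm$. This proves \eqref{sums}. By Fubini's theorem, \eqref{sums} holds in $\bP_\nu$-probability for all but a vanishing proportion of the forests.

Now start the walk at any $v\in V$, and let $x_0$ be the root of the tree containing $v$. Write $L_x(1+y)=L_x'+L_x''$, where $L'_x=L_x(1)$. By \eqref{heat}, the law of the trace after clock $1$ has density $1+o(1)$ with respect to $\bP_\nu$, uniformly in $v$. So \eqref{sums} applies with $L''$ in place of $L(y)$. Given the whole trace, the probability of $\{U\le1+y\}$ is at least
\[
\prod_x\big(1-q_x(L_x'')\big)=\exp\big(-S^++O(S_2)\big)
\]
when $S_2\le1/4$. It is at most
\[
\exp\Big(-\sum_{x\ne x_0}q_x(L_x'+L_x'')\Big)\le\exp\Big(-S^-+\sqrt{S_2}+\sum_{x\in H'}q_x(L_x''+y_3)\one_{\{L_x'>y_3\}}\Big).
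\]
Condition on the trace after clock $1$, and let $x_1$ be its starting point. For $x\in H'$, the bounds \eqref{heat} show that the conditional mean of $L'_x$ is
\[
\frac1{\hk_1(x_0,x_1)}\int_0^1\hk_t(x_0,x)\,\hk_{1-t}(x,x_1)\,dt\le C\big(1+\sqrt{r_x\log N}\big)=o(y_3).
\]
So the last sum in the upper bound has conditional mean $o(1)S^-$, uniformly in $v$. Hence $\bP_v(U\le1+y(s))\to e^{-e^{-s}}$, uniformly in $v$. Since $y'(s)\sim z_0/2\to\infty$ and the limit is continuous and monotone in $s$, we obtain
\begin{equation}\label{clocklaw}
\max_v\,\sup_s\big|\bP_v(2\sqrt U\le z_0+s)-e^{-e^{-s}}\big|\to0\qquad\text{in probability.}
\end{equation}

\subsection{The expectation}

By \eqref{clocklaw}, with high probability the walk covers $G$ within clock $y(0)$ with probability at least $1/4$, from every start. Restarting at multiples of $y(0)$ gives
\begin{equation}\label{crude}
\max_v\bE_vU\le4y(0)\le C\log^2N .
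\end{equation}
We now show that both tails of $(U-y(0))/z_0$ are uniformly integrable under $\bP_\nu$. Let $\P$ denote $\bP_\nu$ averaged over the trees.

For $y\ge y_*$, Lemma \ref{minimum}, Proposition \ref{tree}(a) and Lemma \ref{lln}(a) give $\P(U>y)\le N^{-c'}+CN\Psi(y)$. So, for fixed $s$,
\[
\int_{y(s)}^{4y(0)}\P(U>y)\,dy\le\big(Ce^{-s}+o(1)\big)z_0,\qquad\P(U>4y(0))\le N^{-c'} .
\]
By the second bound, \eqref{crude} and the Markov property, $\bE_\nu(U-4y(0))_+\to0$ in probability.

For the lower tail, Proposition \ref{tree}(a) and Lemma \ref{lln}(c) give, for $y\ge y_2$,
\[
\P(U\le y)\le\bE_\nu\exp\Big(-\sum_x\bar F(L_x(y)/a)\Big)\le e^{-c'N\Psi(y)}+CN^{-1/4}.
\]
By \eqref{psi} and \eqref{center}, $N\Psi(y(-t))\ge c'e^{t/2}$ for $0\le t\le z_0-2\sqrt{y_2}$. Therefore, for fixed $s>0$,
\[
\int_0^{y(-s)}\P(U\le y)\,dy\le z_0\int_s^\infty\exp(-c'e^{t/2})\,dt+o(z_0).
\]

Apply Markov's inequality over the trees to these two integrals, and let $s\to\infty$. Together with \eqref{clocklaw}, this gives $\bE_\nu U=y(0)+(\gamma+o(1))z_0/2$ in probability. Finally, \eqref{heat} gives $\max_v\bE_vU\le1+(1+C\delta\log N)\bE_\nu U$. Hence
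\begin{equation}\label{clockmean}
2\sqrt{\max_v\bE_vU}-z_0\to\gamma\qquad\text{in probability.}
\end{equation}

\subsection{From the clock to the number of steps}

Let $m=|E|$. In view of \eqref{clocklaw} and \eqref{clockmean}, it suffices to prove that
\begin{equation}\label{convert}
\max_v\bE_v\big(a\taucov/(2m)-U\big)^2\to0\qquad\text{in probability.}
\end{equation}

Let $R_*$ be the resistance diameter of $G$. With $b=\lceil1/a\rceil$ we have $\alpha_h\le\mu^{h-b}\alpha_b\le Ca\mu^h$ for $h\ge b$. This and \eqref{hyp} give $R_*\le Ca^{-1}\log N$ with high probability. We also have $\E|T_x|=1/(1-\mu)$ and $\Var|T_x|=\mu/(1-\mu)^3$, so $m\ge c'k/a$ with high probability.

Let $u$ be a potential on $G$ whose combinatorial Laplacian is $\deg/(2m)-\nu$. We bound its energy $\cE(u)$ by Thomson's principle. First push the mass of each tree to its root. The edge above a subtree with $j$ vertices carries $(2j-1)/(2m)$. On $H$ there remains the source $\beta/(2m)-\nu$, where $\beta_x=d_x+2(|T_x|-1)$, and we route it electrically. This gives
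\[
\E\big[(2m)^2\cE(u)\big]\le4k\,\E|T_x|\,\E|T_x|^2+d^{\mathsf T}gd+4\Var|T_x|\operatorname{tr}g\le CkN^{1/2}a^{-4},
\]
by (A) and \eqref{hyp}. So with high probability $\cE(u)\le N^{-1/3}/a$. The oscillation of $u$ is then at most $\sqrt{\cE(u)R_*}=o(1/a)$.

Let $X_t$ be the walk, $J_t$ its number of jumps, and $A_t$ the clock divided by $a$. Then
\[
\mathcal M_t=u(X_t)+J_t/(2m)-A_t
\]
is a martingale. Stop it at the time $t_c$ at which $G$ is covered, so that $J_{t_c}=\taucov$ and $aA_{t_c}=U$.

For $x\in V$, a potential with Laplacian $\delta_x-\nu$ has oscillation at most $R_*$. Optional stopping for the associated martingale shows that the mean time spent at $x$ before $t_c$ is at most $\bE_vU/a+R_*$. By \eqref{crude}, this is at most $Ca^{-1}\log^2N$. Summing the squared jumps of $\mathcal M$, we obtain
\[
\bE_v(\mathcal M_{t_c}-\mathcal M_0)^2\le Ca^{-1}\log^2N\,\big(\cE(u)+1/m\big)=o(a^{-2}).
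\]
This proves \eqref{convert}, and with it Theorem \ref{general}.\qed

\section{Cover time for the supercritical Erd\H{o}s--R\'enyi graph}

In this section we prove Theorem \ref{giant}. We use the structure theorem of Ding, Kim, Lubetzky and Peres \cite{DKLP} for $\eps\to0$, and of Ding, Lubetzky and Peres \cite{DLubP} for fixed $c$.

\begin{theorem}[\cite{DKLP,DLubP}]\label{structure}
Under the assumptions of Theorem \ref{giant}, construct a graph $G$ as follows.
\begin{enumerate}
\item[(a)] Let $\Lambda$ be normal with mean $c-\mu$, and with variance $1/(\eps n)$ if $\eps\to0$ and $1/n$ if $c$ is fixed. Let $D_1,\dots,D_n$ be i.i.d.\ Poisson$(\Lambda)$, conditioned on $\sum_iD_i\one_{\{D_i\ge3\}}$ being even. The kernel $\K$ is the random multigraph (configuration model) whose degrees are those $D_i$ that are at least $3$.
\item[(b)] Replace each edge $e$ of $\K$ by a path of length $\ell_e$, where the $\ell_e$ are i.i.d.\ with $\P(\ell_e=j)=(1-\mu)\mu^{j-1}$. Call the result $H$.
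\item[(c)] Attach an independent PGW$(\mu)$ tree to each vertex of $H$.
\end{enumerate}
Then every graph property that holds for $G$ with high probability also holds for $\GC$ with high probability.
\end{theorem}

We have $c-\mu=c\rho$ and $e^{-c\rho}=1-\rho$. Applying Chebyshev's inequality at each step of the construction gives
\begin{equation}\label{sizes}
k=\big(1+O_{\P}(N^{-1/2})\big)\rho(1-\mu)n,\qquad|E|=\big(1+O_{\P}(N^{-1/2})\big)\,2a\varphi(c)n .
\end{equation}
So the two meanings of $N$ agree up to a factor $1+o(1)$, and $|E|/(2a)$ may be replaced by $\varphi(c)n$ in the conclusion of Theorem \ref{general}. It remains to verify (A) and (B), and to show that $W\to\E e^{\cR}$ in probability. It is enough that the constant $C$ in (A) and (B) be tight, since we may condition on $H$ and discard an event of arbitrarily small probability.

With high probability, the following all hold:
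\begin{itemize}
\item the number of vertices of $\K$, its number of edges and the sum of its squared degrees are all of order $N$;
\item the degrees of $\K$ are at most $\log N$;
\item $\ell_{\max}=\max_e\ell_e\le Ca^{-1}\log N$.
\end{itemize}
By \cite[Lemma 5.3]{BKW}, a random multigraph on $n'$ vertices with degrees between $3$ and $(n')^{0.02}$ is an edge expander with high probability. That is, for an absolute constant $\iota>0$, every set $S$ with at most half of the total degree has $|\partial S|\ge\iota\sum_{v\in S}d_v$.

\subsection{Verification of the hypotheses}

Let $\nu_\K$ be the probability measure on the vertices of $\K$ proportional to the degrees, and let $e^\pm$ be the ends of an edge $e$. Cheeger's inequality gives, for every function $u$,
\begin{equation}\label{cheeger}
\sum_{v\in\K}d_v\big(u(v)-\nu_\K(u)\big)^2\le C\sum_{e\in\K}\big(u(e^+)-u(e^-)\big)^2 .
\end{equation}
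By Cauchy--Schwarz along the paths, every function $u$ on $H$ then satisfies
\begin{equation}\label{poincare}
\sum_{x\in H}\big(u(x)-\nu_\K(u)\big)^2\le C\ell_{\max}^2\,\cE(u).
\end{equation}
Thus $\lambda\ge c'a^2/\log^2N$, and (A) holds.

For a signed measure $\sigma$ on $H$ of total mass zero, let $\|\sigma\|^2=\sigma^{\mathsf T}g\sigma$ be the least energy of a flow with divergence $\sigma$. Then $r_x=a\|\delta_x-\nu\|^2$. Put $\tilde r_x=a\|\delta_x-\nu_\K\|^2$. By duality, \eqref{poincare} gives $a\|\nu-\nu_\K\|^2\le C\log^2N/N$.

Next give every edge of $\K$ unit resistance. By \eqref{cheeger}, the electric current $i$ from a probability measure $\sigma$ to $\nu_\K$ satisfies
\begin{equation}\label{current}
\sum_{e'\in\K}i_{e'}^2\le C\sum_v\sigma(v)^2 .
\end{equation}
Let $x$ lie on the path replacing $e$. Send a flow of $1/2$ from $x$ to each end of this path, and add the current $i$ from $\frac12(\delta_{e^+}+\delta_{e^-})$ to $\nu_\K$. This shows that
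\begin{equation}\label{flow}
\tilde r_x\le\sum_{e'}j_{e'}^2\,a\ell_{e'},\qquad\text{where}\quad j_{e'}=|i_{e'}|+\tfrac12\one_{\{e'=e\}}\quad\text{and}\quad\sum_{e'}j_{e'}^2\le C .
\end{equation}
The $j_{e'}$ depend only on $\K$ and $e$. In particular $\tilde r_x\le C\log N$, and hence $\max_x|r_x-\tilde r_x|\to0$.

To obtain an exponential moment of order greater than $1$, we must bound the $j_{e'}$ away from $1$. If $e'$ is not a bridge, then deleting it reduces the expansion by at most a factor of $2$, so all effective resistances in $\K\setminus e'$ are bounded. The effective resistance across $e'$ in $\K$ is therefore at most some constant $\varrho<1$. By reciprocity, every unit electric current through $e'$ is also at most $\varrho$.

If $e'$ is a bridge, then its smaller side $S$ has total degree at most $1/\iota$. Call an edge \emph{exceptional} if it has an end in such a set $S$. Each such $S$ contains a cycle, since degrees are at least $3$. The number of cycles of bounded length in $\K$ is tight, so the number of exceptional edges is tight.

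Suppose that $e$ is not exceptional. Then the current $i$ through any bridge is $\nu_\K(S)=o(1)$. Moreover $|i_e|\le\varrho/2$, because the currents from $e^+$ and from $e^-$ cross $e$ in opposite directions. So $j_{e'}\le(1+\varrho)/2$ for all $e'$. Fix $\theta>1$ with $\theta(1+\varrho)^2/4<1$. The $a\ell_{e'}$ are independent, and each is stochastically dominated by $a$ plus a standard exponential variable. Therefore \eqref{flow} gives
\[
\E\Big[(1+a\ell_e)\max_{x\text{ on }e}e^{\theta\tilde r_x}\,\Big|\,\K\Big]\le C .
\]
For an exceptional $e$, the quantity in brackets is tight, again by \eqref{flow}. The path replacing $e$ can be cut into at most $C(1+a\ell_e)$ paths with at most $\lceil1/a\rceil$ vertices each. Summing over $e$ and applying Markov's inequality gives (B).

\subsection{The constant}

Root $H$ at a uniform vertex $x$, and give each edge resistance $a$. Regard the root and the kernel vertices as the only vertices, so that the paths between them become weighted edges. For each fixed $j$, the first $j$ levels around $x$ converge in law to those of the tree defining $\cR$. Indeed, for fixed $c$:
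\begin{itemize}
\item the degree of a uniform vertex of $H$ is asymptotically distributed as $D$;
\item the distances to the next kernel vertices are independent and geometric;
\item a size-biased kernel degree, minus one, is again distributed as $D$.
\end{itemize}
As $c\to1$, almost all kernel degrees equal $3$, almost all vertices of $H$ have degree $2$, and $a\ell_e$ becomes standard exponential. The neighborhoods of two independent uniform roots are asymptotically independent.

Let $\cR_j$ be the resistance from the root to level $j$ in the limit tree. Then $\cR_j\uparrow\cR$, and $\cR<\infty$ because the equally splitting flow has finite expected energy. We claim that $\tilde r_x-\cR_j\to0$ in probability, as $n\to\infty$ and then $j\to\infty$, under a coupling of the neighborhoods.

For the lower bound, use the voltage between the root and level $j$ as a test function. Its support has $\nu_\K$-measure $o(1)$, so $\tilde r_x\ge\cR_j-o(1)$.

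For the upper bound we build a flow in three stages. First use the unit current from the root to level $j$, which has energy $\cR_j$. Let $\sigma_j$ be its exit distribution. The current along the path to a vertex $v$ of level $j$ is at least $\sigma_j(v)$, so $\sigma_j(v)^2$ times the resistance of that path is at most $\cR$. The least resistance of such a path tends to infinity. For fixed $c$ this holds since $\omega\ge a$, and for $c\to1$ it holds because the Yule process does not explode. Hence $\sum_v\sigma_j(v)^2\to0$ almost surely.

Second, continue from level $j$ to level $2j$ by splitting the flow equally at each vertex. Given the first $j$ levels, the expected energy of this stage is at most $C\sum_v\sigma_j(v)^2$. The resulting exit distribution $\sigma$ has $\sum_v\sigma(v)^2\le2^{-j}$.

Third, route $\sigma$ to $\nu_\K$ by the current in \eqref{current}. The edges within the first $2j$ levels have maximal resistance $O_{\P}(j)$. Up to a vanishing error in total variation, the lengths of all other edges are independent of $\sigma$ and $\K$, and their resistances have bounded mean. So this stage has energy $O_{\P}(j2^{-j})$. The triangle inequality for the square root of the energy now proves the claim.

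Thus, for independent uniform vertices $x$ and $x'$, the pair $(r_x,r_{x'})$ converges in law to two independent copies of $\cR$. So the empirical distribution of $(r_x)_{x\in H}$ converges in probability to the law of $\cR$. The last bound in \eqref{hyp} provides uniform integrability. It follows that $\E e^{\cR}<\infty$ and that $W\to\E e^{\cR}$.

Theorem \ref{general} and \eqref{sizes} now give both assertions of Theorem \ref{giant} for $G$, since $\sqrt{z_n^2+2sz_n}=z_n+s+o(1)$. Theorem \ref{structure} transfers them to $\GC$.\qed

\section{A concluding remark}

Theorem \ref{giant} does not treat average degrees tending to infinity. In that range the relevant trees become short, and one expects the integral $\Psi$ to be replaced eventually by a few terms of a sum. It would be more interesting to know whether the near-critical formula is universal. In particular, does it hold, with the same two constants $B(0)$ and $\E e^{\cR}$, for slightly supercritical percolation on high-girth expanders and on the hypercube, whose critical clusters were studied in \cite{BDNP}? The estimates of Section \ref{sec-tree} do not involve the underlying graph. What is missing is a substitute for the independence between the core and the trees.

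\end{document}
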